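\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\Qbar}{\overline{\Q}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\im}{Im}

\title{Zilber--Pink for Curves in $Y(1)^n$ with Torsion Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture for a curve in $Y(1)^n$ over $\Qbar$, of any genus, when the differences of its boundary points are torsion in its Jacobian. We also prove it for every curve whose Jacobian has rank zero over a field of definition. Both results follow from a height bound, polynomial in the degree, for points satisfying a single modular relation.
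\end{abstract}

\maketitle

\section{Introduction}

The modular curve $Y(1)$ is the affine line over $\Q$, with coordinate the $j$-invariant. A \textbf{special subvariety} of $Y(1)^n$ is an irreducible component of a locus defined by conditions of two kinds: that a coordinate $j_a$ equal a given CM $j$-invariant, or that two coordinates satisfy a modular equation $\Phi_N(j_a,j_b)=0$. A curve is \textbf{Hodge generic} if it lies in no proper special subvariety. Such a curve should rarely satisfy two independent conditions at once.

\begin{conjecture}[Zilber--Pink]\label{conj}
Let $Z\subset Y(1)^n$ be an irreducible Hodge generic curve over $\Qbar$. Then only finitely many points of $Z$ lie on a special subvariety of codimension at least $2$.
\end{conjecture}

Let $C$ be the smooth projective model of $Z$, and let $P_a$ be the divisor of poles of $j_a$ on $C$. The closest earlier results are the following.
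\begin{itemize}
\item Habegger and Pila \cite{HP} prove the conjecture for \emph{asymmetric} curves, for which there is at most one coincidence among the nonzero integers $\deg P_a$. This builds on a height bound of Habegger \cite{Habegger}.
\item Daw and Orr \cite{DO} prove it when all the $P_a$ have a point in common, using G-functions. Papas \cite{PapasBoundary} extends their method to certain boundary points whose finite coordinates are CM.
\item A recent preprint of Papas \cite{Papas3} treats all curves in $Y(1)^3$. The analogous problem for curves in $\mathcal A_2$ is treated in \cite{OpenAI} and its companion preprints.
\end{itemize}

Our hypothesis concerns the classes of the divisors $P_a$. We say that a pair $\{a,b\}$ is \textbf{obstructed} if $P_a-P_b$ has degree $0$ and its class in $\Jac(C)$ has infinite order.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds for every curve with at most one obstructed pair.
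\end{theorem}

\begin{corollary}\label{cor:main}
Conjecture \ref{conj} holds, for every $n$, in each of the following cases.
\begin{enumerate}
\item The difference of any two poles of coordinate functions is torsion in $\Jac(C)$.
\item The curve $Z$ is defined over a number field $k$ for which $\Jac(C)(k)$ is finite.
\item The curve $C$ is a modular curve or a Fermat curve, and the coordinates have poles only at its cusps.
\end{enumerate}
\end{corollary}

In Example \ref{ex} we give such curves, of arbitrarily large genus, whose coordinates all have the same degree and pairwise disjoint poles. Theorem \ref{thm:main} is deduced from the following bound, which needs only one modular relation.

\begin{theorem}\label{thm:height}
Let $C$ be a smooth projective geometrically integral curve over a number field $k$. Let $j_1,j_2\in k(C)$ be functions, not both constant, which satisfy no modular equation identically, and suppose that the pair $\{1,2\}$ is not obstructed. There are constants $c,\kappa$ with the following property. If $x\in C(\Qbar)$ has degree $d$ over $k$, the values $j_1(x),j_2(x)$ are finite and not CM, and $\Phi_N(j_1(x),j_2(x))=0$, then
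\[
h(j_1(x))+h(j_2(x))\le c\,d^\kappa\qquad\text{and}\qquad N\le c\,d^\kappa .
\]
\end{theorem}

\subsection{Key Components of the Proof}
An isogeny determines an algebraic number $\delta$, the ratio of the discriminants of its source and target. Up to a power of $N$, this is a value of the classical modular unit $\Delta(\tau)/\Delta(N\tau)$. At each place, $|\delta|$ is close to $\max(1,|j_2|)/\max(1,|j_1|)$. Summing logarithms over all places gives the comparison of heights behind the asymmetric case.

We use the estimate one place at a time. If $m(P_1-P_2)$ is the divisor of a function $u$, then $\beta=\delta^m/u(x)$ has height about $\log N$, even if the height of $x$ is a power of $N$. When $x$ is close to a pole of $j_1$, a root of $\beta$ gives a very good approximation to a quotient of periods. Transcendence measures then limit how close $x$ can be.

\subsection{Connection to Open Problems}
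We do not prove Conjecture \ref{conj} in full. For an obstructed pair, $\delta$ gives a point of a $\mathbf G_m$-torsor over $C$ no power of which is trivial, and we have no substitute for $\beta$. Theorem \ref{thm:height} is also weaker than Habegger's conjecture \cite{Habegger} that the height is $O(\log 2N)$ independently of $d$.

\subsection{Outline}
Section \ref{sec:background} states the results we quote. In Section \ref{sec:small} we construct $\beta$. Section \ref{sec:tate} proves an approximation measure for a $p$-adic period, and Section \ref{sec:local} bounds the proximity of $x$ to a pole. The main results are deduced in Section \ref{sec:proofs}.

\section{Background}\label{sec:background}

\subsection{Heights}
Absolute values on a number field $K$ extend the usual ones on $\Q$. We put $n_v=[K_v:\Q_v]/[K:\Q]$, so that the Weil height is $h(\alpha)=\sum_v n_v\log^+|\alpha|_v$. For $\alpha\ne0$ we have
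\begin{equation}\label{eq:liouville}
\sum_v n_v\bigl|\log|\alpha|_v\bigr|=2h(\alpha).
\end{equation}
In particular $\bigl|\log|\alpha|_v\bigr|\le 2[K:\Q]h(\alpha)$, which we call Liouville's inequality. For local heights and Siegel's lemma we refer to \cite[Chapter 2]{BG}. A term $O_v(1)$ is bounded by a constant which depends only on the place of the base field $k$ below $v$ and which is zero for almost all places.

\subsection{Discriminants and Tate Curves}
For an elliptic curve $E$ with a nonzero invariant differential $\omega$, the discriminant satisfies $\Delta(E,a\omega)=a^{-12}\Delta(E,\omega)$. Over $\C$ or $\C_p$, the curve $\mathbf G_m/q^{\Z}$ with differential $dz/z$ has discriminant
\[
\Delta(q)=q\prod_{i\ge1}(1-q^i)^{24}.
\]
Over $\C_p$, an elliptic curve has this form exactly when $|j|>1$. An isogeny of degree $N$ between two such curves over $\C_p$ is induced by $z\mapsto z^a$ for an integer $a$ dividing $N$. Near $j=\infty$, the parameter $q$ is a convergent power series in $1/j$ with integer coefficients and leading term $1/j$.

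\subsection{Isogeny Estimates and Transcendence}

\begin{theorem}[Masser--W\"ustholz; see {\cite[Th\'eor\`eme 1.4]{GR}}]\label{thm:isogeny}
If two elliptic curves $E_1,E_2$ over a number field of degree $D$ are isogenous over $\Qbar$, there is an isogeny between them of degree $O\bigl(D^3(1+h(j(E_1)))^2\bigr)$.
\end{theorem}

Between curves without CM, a cyclic isogeny is unique up to sign and has minimal degree. So Theorem \ref{thm:isogeny} bounds its degree.

\begin{theorem}[Philippon--Waldschmidt {\cite{PW}}]\label{thm:linear}
Let $G$ be a commutative algebraic group over $\Qbar\subset\C$, with a fixed basis of its Lie algebra over $\Qbar$. Let $(u_1,\dots,u_r)\in\operatorname{Lie}G(\C)$ have algebraic image under the exponential map. There is a constant $\kappa$, depending only on these data, with the following property. Let $D,H\ge2$, and let $\beta_0,\dots,\beta_r$ have height at most $H$ and generate a field of degree at most $D$. If $\Lambda=\beta_0+\sum\beta_iu_i$ is nonzero, then
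\[
\log|\Lambda|\ge-(DH)^\kappa .
\]
\end{theorem}

This is a weak form of their estimate. We use it for $G=\mathbf G_m^2$ and $G=E^2\times\mathbf G_m$. To see that linear forms are nonzero we use the transcendence of $\pi$, and Schneider's theorem \cite{Schneider} that $\Omega/\pi$ is transcendental for every nonzero period $\Omega$ of a pair $(E,\omega)$ over $\Qbar$. We also use the Gelfond--Schneider theorem: if $e^\ell$ and $\ell/2\pi i$ are both algebraic, then $\ell/2\pi i$ is rational.

\subsection{Reduction to Galois Orbits}
The following combines results of Habegger and Pila. They treat points with a CM coordinate unconditionally, and the remaining points by o-minimal counting.

\begin{theorem}[Habegger--Pila {\cite{HP}}]\label{thm:HP}
Let $Z\subset Y(1)^n$ be an irreducible Hodge generic curve over $\Qbar$. Suppose there are constants $c,\kappa$ such that
\[
\max(N,N')\le c\,[\Q(x):\Q]^\kappa
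\]
whenever $x\in Z(\Qbar)$ satisfies $\Phi_N(x_a,x_b)=\Phi_{N'}(x_{a'},x_{b'})=0$ for two distinct pairs $\{a,b\}$ and $\{a',b'\}$, with none of these coordinates CM. Then Conjecture \ref{conj} holds for $Z$.
\end{theorem}

\section{A Number of Small Height}\label{sec:small}

Let $C,k,j_1,j_2,x,d,N$ be as in Theorem \ref{thm:height}. Put $K=k(x)$ and
\[
\mathfrak h=h(j_1(x))+h(j_2(x)),\qquad L=\log(N+2)+\log(\mathfrak h+3).
\]
Implied constants, and exponents denoted by $\kappa$, depend only on $C,k,j_1,j_2$ and on choices made independently of $x$.

Choose elliptic curves $E_1,E_2$ over $\Qbar$ with $j(E_i)=j_i(x)$, and a cyclic isogeny $\varphi\colon E_1\to E_2$ of degree $N$. For a nonzero invariant differential $\omega$ on $E_2$, define
\[
\delta=\frac{\Delta(E_1,\varphi^*\omega)}{\Delta(E_2,\omega)}.
\]
This is independent of $\omega$ and of the models. Since $\varphi$ is unique up to sign, $\delta$ is fixed by $\operatorname{Gal}(\Qbar/K)$. Hence $\delta\in K^\times$.

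\begin{lemma}\label{lem:delta}
Write $\log|\delta|_v=\log^+|j_2(x)|_v-\log^+|j_1(x)|_v+e_v$. Then $\sum_v n_v|e_v|\ll L$.
\end{lemma}

\begin{proof}
Let $v$ be finite. Pass to an extension over which $\varphi$ is defined and both curves are semistable, and let $\omega_i$ be N\'eron differentials. Then $\log|\Delta(E_i,\omega_i)|_v=-\log^+|j_i(x)|_v$. Write $\varphi^*\omega_2=a\omega_1$. Both $\varphi$ and its dual extend to the N\'eron models, so $|N|_v\le|a|_v\le1$. Thus $|e_v|\le-12\log|N|_v$, and the finite places contribute at most $12\log N$.

For a complex elliptic curve put $\|\Delta\|(E)=|\Delta(E,\omega)|\bigl(\int_E|\omega\wedge\overline\omega|\bigr)^6$. The $q$-expansions on the standard fundamental domain give
\[
\log\|\Delta\|(E)=-\log^+|j(E)|+O\bigl(\log(3+\log^+|j(E)|)\bigr).
\]
At an archimedean place we have $|\delta|_v=N^{-6}\|\Delta\|(E_1)/\|\Delta\|(E_2)$. By concavity of the logarithm, these places contribute $O(L)$.
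\end{proof}

If $\deg P_1\ne\deg P_2$, we recover the known argument. The product formula and Lemma \ref{lem:delta} give $|h(j_1(x))-h(j_2(x))|\ll L$. One of $\pm(P_1-P_2)$ is ample, so
\begin{equation}\label{eq:asymmetric}
\mathfrak h\ll L.
\end{equation}

For the rest of this section and in Section \ref{sec:local}, assume that $\deg P_1=\deg P_2$. Then $j_1$ and $j_2$ are both nonconstant. Since the pair is not obstructed, we can fix $m\ge1$ and $u\in k(C)^\times$ with
\[
\operatorname{div}(u)=m(P_1-P_2).
\]

\begin{proposition}\label{prop:small}
The number $\beta=\delta^m/u(x)\in K^\times$ satisfies $h(\beta)\ll L$.
\end{proposition}

\begin{proof}
The function $\log^+|j_i|_v$ is a local height for $P_i$, and $-\log|u|_v$ is one for $\operatorname{div}(u)$. Two local heights for the same divisor differ by $O_v(1)$, so
\[
\log|u(x)|_v=m\bigl(\log^+|j_2(x)|_v-\log^+|j_1(x)|_v\bigr)+O_v(1).
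\]
Therefore $\log|\beta|_v=me_v+O_v(1)$. Apply Lemma \ref{lem:delta} and \eqref{eq:liouville}.
\end{proof}

\section{Approximating a Tate Period}\label{sec:tate}

Let $E\colon Y^2=X^3+AX+B$ be an elliptic curve with $A,B\in\mathcal O_k$ and with all its $2$-torsion defined over $k$. Let $w$ be a finite place with $|j(E)|_w>1$, and let $\C_w$ be the completion of an algebraic closure of $k_w$. Under the Tate uniformization $\C_w^\times/q^\Z\to E(\C_w)$, the differential $dX/2Y$ pulls back to $\varpi\,dz/z$ for some $\varpi\in\C_w^\times$.

Bertrand \cite{Bertrand} proved that $\varpi$ is transcendental. We need a measure that is polynomial in the degree, and we obtain one by making the Gelfond--Schneider argument quantitative. In this section constants depend only on $E,k,w$, and $|\cdot|$ is the absolute value of $\C_w$.

\begin{proposition}\label{prop:tate}
Let $D,H\ge2$. If $\alpha\in\C_w$ is algebraic of degree at most $D$ and height at most $H$, then
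\[
-\log|\varpi-\alpha|\le c\,(DH)^4.
\]
\end{proposition}

\begin{proof}
Put $\eta=|\varpi-\alpha|$. We may assume $\eta<\min(1,|\varpi|)$, so that $|\alpha|=|\varpi|$ and $\alpha\ne0$. Let $M=\lceil c_1(DH)^2\rceil$, where $c_1$ is a large constant.

\emph{The auxiliary polynomial.} The point $z=-1$ maps to a point $(e,0)$ of order $2$, with $e\in\mathcal O_k$. Consider the derivation
\[
\mathcal D_\xi=z\frac{\partial}{\partial z}+\xi\Bigl(2Y\frac{\partial}{\partial X}+(3X^2+A)\frac{\partial}{\partial Y}\Bigr).
\]
For $Q=Q_0(z)+Q_1(z)X$ with $\deg Q_0,\deg Q_1<2M$, put $\gamma_i(\xi)=(\mathcal D_\xi^iQ)(-1,e,0)$. This is a linear form in the $4M$ coefficients of $Q$. For $i\le 11M$, its coefficients are polynomials in $\xi$ of degree at most $i$. Their coefficients lie in $\mathcal O_k$ and have all conjugates of size $M^{O(M)}$.

The logarithm of the root discriminant of $k(\alpha)$ is $O(DH)$. By the Bombieri--Vaaler form of Siegel's lemma, there is a nonzero $Q$ over $k(\alpha)$, of projective height $O(M(H+\log M))$, such that
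\[
\gamma_i(\alpha)=0\qquad(0\le i<3M).
\]
Scale $Q$ so that a coefficient of largest absolute value at $w$ is $1$.

\emph{The zero estimate.} Let $(X_\alpha(T),Y_\alpha(T))$ be the formal solution of
\[
X'=2\alpha Y,\qquad Y'=\alpha(3X^2+A)
\]
with initial value $(e,0)$. Then $X_\alpha-e$ has order exactly $2$. The $\gamma_i(\alpha)$ are the derivatives at $T=0$ of $Q(-\exp T,X_\alpha(T))$. We claim that the order $\nu$ of this series is at most $11M$.

Suppose otherwise. Then $Q_1\ne0$. With $\rho=-Q_0/Q_1$, the series $X_\alpha(T)-\rho(-\exp T)$ has order greater than $9M$. In particular $\rho$ is not constant. Moreover, the rational function
\[
(z\rho')^2-4\alpha^2(\rho^3+A\rho+B)
\]
vanishes to order at least $9M$ at $z=-1$. Its product with $Q_1^4$ is a polynomial of degree at most $8M$, so it is identically zero. This gives a nonconstant map $\mathbf P^1\to E$, which is impossible.

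Thus $3M\le\nu\le11M$ and $\gamma_\nu(\alpha)\ne0$. Liouville's inequality gives
\begin{equation}\label{eq:lower}
\log|\gamma_\nu(\alpha)|\ge-O\bigl(DM(H+\log M)\bigr).
\end{equation}

\emph{The analytic estimate.} Regard $X$ as a meromorphic function of $z\in\C_w^\times$, and let
\[
\Theta(z)=(1-z)\prod_{i\ge1}(1-q^iz)(1-q^i/z).
\]
The functions $\Theta^2$ and $\Theta^2X$ are analytic on $\C_w^\times$, and both satisfy $f(qz)=z^{-2}f(z)$. Hence their Gauss norms at radius $r$ satisfy $\log|f|_r\le O(1+\log^2r)$. For $g=\Theta^2Q(z,X(z))$ and $R\ge1$ we obtain
\[
\log|g|_{\exp R}\le2MR+c_2R^2,\qquad \log|g|_{\exp(-R)}\le c_2R^2.
\]

The Taylor coefficients of $Q(z,X(z))$ in $T=\log(-z)$ are $\gamma_i(\varpi)/i!$. For $i\le\nu$ we have $|\gamma_i(\varpi)-\gamma_i(\alpha)|\le e^{O(M)}\eta$. Changing to the variable $z+1$ and multiplying by $\Theta^2$ costs a further factor $e^{O(M)}$. So we can write
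\[
g=g_0+(z+1)^\nu g_1,
\]
where $g_1$ is analytic on $\C_w^\times$, and $g_0$ is a polynomial of degree less than $\nu$ with coefficients of size at most $e^{O(M)}\eta$. Since $\Theta(-1)\ne0$, comparing coefficients of $(z+1)^\nu$ also gives
\begin{equation}\label{eq:compare}
|\gamma_\nu(\alpha)|\le e^{O(M)}\max(|g_1(-1)|,\eta).
\end{equation}

Take $R=M/(4c_2)$, and suppose $\log\eta\le-c_3M^2$ with $c_3$ large. Then $|g_0|_r\le1$ for $r\le\exp R$. Since $\nu\ge3M$,
\[
\log|g_1|_{\exp R}\le-MR+c_2R^2,\qquad \log|g_1|_{\exp(-R)}\le c_2R^2.
\]
The function $\log|g_1|_r$ is convex in $\log r$, so
\[
\log|g_1(-1)|\le-\tfrac12MR+c_2R^2=-M^2/(16c_2).
\]
Now \eqref{eq:lower} and \eqref{eq:compare} give $M\ll D(H+\log M)$, which is false when $c_1$ is large. Hence $\log\eta>-c_3M^2$.
\end{proof}

\section{Places Close to a Pole}\label{sec:local}

\subsection{Local Expansions}
Fix a pole $s$ of $j_1$. We may enlarge $k$ by a fixed finite extension, so assume $s\in C(k)$. Let $t\in k(C)$ be a uniformizer at $s$.

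Call a nonzero series in $k((t))$ \textbf{admissible} if it converges on a punctured disc at every place and has integral coefficients at almost all places. The expansions of nonzero rational functions are admissible, by Eisenstein's theorem. So are products, quotients and nonzero differences of admissible series. If $j_i$ has a pole at $s$, then its Tate parameter $q_i$ and the series $\Delta(q_i)$ are admissible.

We use only finitely many such series. For each place $w$ of $k$, choose a neighbourhood $U_w\subset C(\C_w)$ of $s$ which $t$ maps isomorphically onto a disc $|t|<r_w\le1$. We take it small enough that each series $f=ct^e+\cdots$ converges there for $t\neq 0$, represents the corresponding function, and satisfies
\[
f=ct^e(1+O(|t|)),\qquad \log|f|=e\log|t|+O_w(1).
\]
For almost all $w$ we take $U_w$ to be the residue disc of $s$, with $r_w=1$. We may shrink finitely many of the $U_w$ as needed.

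A place $v\mid w$ of $K$ is \textbf{close} if the image of $x$ in $C(\C_w)$ lies in $U_w$. For such a place put $\lambda_v=-\log|t(x)|_v$, and put $\lambda_v=0$ otherwise. Up to $O_v(1)$, this is a local height for the ample divisor $s$. Therefore
\begin{equation}\label{eq:proximity}
\mathfrak h\ll1+\sum_v n_v\lambda_v .
\end{equation}

In this section we call an algebraic number \textbf{small} if it has degree $O(d)$ and height $O(L)$. By Proposition \ref{prop:small}, $\beta$ is small. So is an integer of size $N^{O(1)}$. A bounded number of field operations and extractions of roots of bounded order preserves smallness. At a close place we write $t$ for $t(x)$.

At an archimedean place, write $E_i=\C/(\Z+\tau_i\Z)$ with $\im\tau_i>0$. Then $\varphi$ is multiplication by a number $\mu$, and there are integers $a,b,a',b'$ with
\begin{equation}\label{eq:matrix}
\mu=a+b\tau_2,\quad \mu\tau_1=a'+b'\tau_2,\quad ab'-a'b=N,\quad |\mu|^2=N\frac{\im\tau_2}{\im\tau_1}.
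\end{equation}
Put $q_i=\exp(2\pi i\tau_i)$. At a finite place where both curves are Tate curves, let $q_i$ be their parameters, and let $\mu$ be the divisor of $N$ for which $\varphi$ is induced by $z\mapsto z^\mu$. In both cases
\begin{equation}\label{eq:beta}
\beta=\mu^{-12m}\,\frac{\Delta(q_1)^m}{\Delta(q_2)^m\,u(x)}.
\end{equation}
When $j_i$ has a pole at $s$, we always take for $q_i$ the value of its series in $t$.

\subsection{A Pole of One Coordinate}

\begin{proposition}\label{prop:one}
If $j_2(s)$ is finite, then $\sum_v n_v\lambda_v\ll(dL)^\kappa$.
\end{proposition}

\begin{proof}
Enlarging $k$, fix a curve $E_0$ with $j(E_0)=j_2(s)$, given by an integral short Weierstrass equation and with rational $2$-torsion. Let $\omega_0=dX/2Y$ and $\Delta_0=\Delta(E_0,\omega_0)$. The series $\Delta(q_1)^m/u$ has order $0$. Let $F_0\in k^\times$ be its constant term.

Suppose $v$ is close and archimedean. Write the period lattice of $(E_0,\omega_0)$ at $v$ as $\Omega_0(\Z+\tau_0\Z)$. These data range over a fixed finite set. With $q_0=\exp(2\pi i\tau_0)$ we have
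\[
\Delta(q_0)=\Delta_0(\Omega_0/2\pi i)^{12}.
\]
The function $j$ on the upper half plane has ramification index at most $3$, so we can choose $\tau_2=\tau_0+O(|t|^{1/3})$. By \eqref{eq:matrix}, $|a|,|b|\ll\sqrt N$. Since $|b|\ll|a+b\tau_0|$, we also have $\mu=(a+b\tau_0)(1+O(|t|^{1/3}))$.

Put $\Omega=a\Omega_0+b\Omega_0\tau_0$, a nonzero period of $E_0$. Then \eqref{eq:beta} becomes
\[
\Bigl(\frac{\Omega}{2\pi i}\Bigr)^{12m}=\frac{F_0}{\beta\Delta_0^m}\bigl(1+O(|t|^{1/3})\bigr).
\]
Hence some $12m$-th root $\alpha$ of $F_0/(\beta\Delta_0^m)$ satisfies
\[
|a\Omega_0+b\Omega_0\tau_0-2\pi i\alpha|\ll\sqrt N\,|t|^{1/3}.
\]
The coefficients $a,b,\alpha$ are small, and the left side is nonzero by Schneider's theorem. Theorem \ref{thm:linear} for $E_0^2\times\mathbf G_m$ gives $\lambda_v\ll(dL)^\kappa$.

Now let $v\mid w$ be finite. If $|j(E_0)|_w\le1$, we may assume that $|j_2|\le1<|j_1|$ on $U_w$; this is automatic for almost all $w$. Potentially good reduction is invariant under isogeny, so $v$ is not close.

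There remain finitely many places $w$, those with $|j(E_0)|_w>1$. Let $q_0$ be the Tate parameter of $E_0$ at such a place, and let $\varpi$ be as in Section \ref{sec:tate}. Then $\Delta(q_0)=\Delta_0\varpi^{12}$. If $v$ is close, then $q_2=q_0(1+O(|t|))$, and \eqref{eq:beta} gives
\[
\varpi^{12m}=\frac{F_0}{\mu^{12m}\beta\Delta_0^m}\bigl(1+O(|t|)\bigr).
\]
Here $\mu$ is an integer dividing $N$. So there is a small $\alpha$ with $|\varpi-\alpha|\ll|t|$. Proposition \ref{prop:tate} gives $\lambda_v\ll(dL)^4$.

The weights $n_v$ above a fixed place of $k$ sum to at most $1$, and the result follows.
\end{proof}

\subsection{A Pole of Both Coordinates}
Suppose now that $j_1$ and $j_2$ have poles of orders $m_1,m_2\ge1$ at $s$. Then
\[
F(t)=\frac{\Delta(q_1)^m}{\Delta(q_2)^m\,u}
\]
is an admissible series of order $0$, and \eqref{eq:beta} reads
\begin{equation}\label{eq:common}
\mu^{12m}\beta=F(t).
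\end{equation}

\begin{lemma}\label{lem:nonconstant}
The series $F$ is not constant.
\end{lemma}

\begin{proof}
Work over $\C$, and remove from $C$ the points where $j_1$ or $j_2$ is $0$, $1728$ or $\infty$. On what remains, $(\tau_1,\tau_2)$ is a multivalued holomorphic map. Its monodromy group in $\operatorname{PSL}_2(\Z)^2$ projects onto a subgroup of finite index in each factor. If it were not Zariski dense in $\operatorname{PGL}_2^2$, Goursat's lemma would make the two rational local systems isomorphic on a finite cover. The two families of elliptic curves would then be isogenous \cite[\S4.4]{Deligne}, contrary to our hypothesis. So the monodromy group is Zariski dense.

If $F$ were constant, then $\Delta(q_1)^m/\Delta(q_2)^m$ would be single-valued. For a fixed $(\tau_1,\tau_2)$ this would give
\[
(c_1\tau_1+d_1)^{12m}=(c_2\tau_2+d_2)^{12m}
\]
for the bottom rows $(c_i,d_i)$ of every element of the monodromy group. By density the identity would hold on all of $\SL_2\times\SL_2$, which is absurd.
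\end{proof}

Write $F=F_0(1+ft^r+\cdots)$ with $F_0,f\in k^\times$ and $r\ge1$. At the finite places we sort the isogenies according to the divisor $\mu$ of $N$, as Daw and Orr do in \cite{DO}.

\begin{proposition}\label{prop:both}
If $j_2(s)=\infty$, then $\sum_v n_v\lambda_v\ll\sigma_0(N)L+(dL)^\kappa$, where $\sigma_0(N)$ is the number of divisors of $N$.
\end{proposition}

\begin{proof}
First consider the close places at which $\mu$ is an integer dividing $N$. These include all close finite places, and the close archimedean places with $b=0$ in \eqref{eq:matrix}. Fix a value of $\mu$ which occurs, and put $\theta=\mu^{12m}\beta/F_0-1\in K$. At each place with this value, \eqref{eq:common} shows that $\theta\ne0$ and
\[
-\log|\theta|_v=r\lambda_v+O_v(1).
\]
Since $h(\theta)\ll L$, these places contribute $O(L)$ by \eqref{eq:liouville}. Summing over $\mu$ gives $O(\sigma_0(N)L)$.

It remains to show that $\lambda_v\ll(dL)^\kappa$ at a close archimedean place with $b\ne0$. We may assume that $\lambda_v$ exceeds a large multiple of $dL$. Choose $\tau_1,\tau_2$ using the principal value of $\log t$ and fixed logarithms of the leading coefficients of $q_1,q_2$. Their real parts are bounded, and $\im\tau_1\asymp\im\tau_2\asymp\lambda_v$. Moreover,
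\begin{equation}\label{eq:taus}
2\pi i(m_2\tau_1-m_1\tau_2)=\ell+G(t),
\end{equation}
where $\ell$ is a fixed logarithm of an algebraic number, and $G\in t\,k[[t]]$ is a fixed series converging near $0$.

By \eqref{eq:matrix} we have $|\mu|\asymp\sqrt N$ and $|a|,|b|,|b'|\ll\sqrt N$. Solving \eqref{eq:matrix} for $\tau_1$ and $\tau_2$ gives $m_2\tau_1-m_1\tau_2=R(\mu)$, where
\[
R(z)=\frac1b\Bigl(m_2b'+m_1a-\frac{m_2N}{z}-m_1z\Bigr).
\]
Define
\[
\varepsilon=(F(t)/F_0)^{1/12m}-1=\frac{f}{12m}\,t^r\bigl(1+O(|t|)\bigr),\qquad \alpha=\frac{\mu}{1+\varepsilon}.
\]
By \eqref{eq:common}, $\alpha^{12m}=F_0/\beta$. So $\alpha$ and $R(\alpha)$ are small. A direct computation gives
\begin{equation}\label{eq:difference}
R(\mu)-R(\alpha)=\frac{B_1\varepsilon+B_2\varepsilon^2}{1+\varepsilon},\qquad B_1=\frac{m_2N/\alpha-m_1\alpha}{b},\quad B_2=-\frac{m_1\alpha}{b}.
\end{equation}
Together with \eqref{eq:taus}, this yields
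\[
|2\pi iR(\alpha)-\ell|\ll\sqrt N\,|t|.
\]
If the left side is nonzero, Theorem \ref{thm:linear} for $\mathbf G_m^2$ gives $\lambda_v\ll(dL)^\kappa$.

Suppose it is zero. Then $\ell/2\pi i$ is rational by the Gelfond--Schneider theorem. If $G$ were identically zero, \eqref{eq:taus} would give a modular equation between $j_1$ and $j_2$. So $G=gt^l+\cdots$ with $g\in k^\times$, and
\[
2\pi i\bigl(R(\mu)-R(\alpha)\bigr)=gt^l\bigl(1+O(|t|)\bigr).
\]
The numbers $B_1,B_2$ are small, and $B_2\ne0$. If $B_1\ne0$, then Liouville's inequality and our lower bound on $\lambda_v$ give $|B_2/B_1|\le|t|^{-1/2}$. Whether or not $B_1$ vanishes, \eqref{eq:difference} therefore has the form $Bt^e(1+O(|t|^{1/2}))$, with $B$ small and nonzero and $e\in\{r,2r\}$. Hence
\[
2\pi i\,(B/g)\,t^{e-l}=1+O(|t|^{1/2}).
\]
If $e\ne l$, Liouville's inequality gives $\lambda_v\ll dL$. If $e=l$, then $2\pi i(B/g)-1$ is nonzero because $\pi$ is transcendental, and Theorem \ref{thm:linear} gives $\lambda_v\ll(dL)^\kappa$.
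\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:height}]
If $\deg P_1\ne\deg P_2$, use \eqref{eq:asymmetric}. Otherwise, combine \eqref{eq:proximity} with Proposition \ref{prop:one} or Proposition \ref{prop:both}. In every case
\[
\mathfrak h\ll\sigma_0(N)L+(dL)^\kappa .
\]
By Theorem \ref{thm:isogeny}, $N\ll d^3(1+\mathfrak h)^2$. For every $\epsilon>0$, both $L$ and $\sigma_0(N)$ are therefore $O_\epsilon\bigl((d(1+\mathfrak h))^\epsilon\bigr)$. Taking $\epsilon$ small, we get
\[
\mathfrak h\ll d^{\kappa+1}(1+\mathfrak h)^{1/2}.
\]
Thus $\mathfrak h\ll d^{2\kappa+2}$, and Theorem \ref{thm:isogeny} gives the bound for $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We verify the hypothesis of Theorem \ref{thm:HP}. Let $k$ be a field of definition of $Z$, and let $x,N,N',\{a,b\},\{a',b'\}$ be as in that theorem. The levels are determined by $x$ and the pairs, so we may discard the finitely many singular points of $Z$. Regard $x$ as a point of $C$, of degree $d$ over $k$.

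One of the two pairs, say $\{a,b\}$, is not obstructed. Since $Z$ is Hodge generic, $j_a$ and $j_b$ satisfy no modular equation identically. They satisfy one at $x$, so they are not both constant. Theorem \ref{thm:height} gives $h(x_a)+h(x_b)\ll d^\kappa$. The divisor $P_a+P_b$ is ample, so every coordinate of $x$ has height $O(d^\kappa)$. Theorem \ref{thm:isogeny} now bounds both $N$ and $N'$ by a polynomial in $d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In each case no pair is obstructed. This is clear in case (1). In case (2), the divisors $P_a$ are defined over $k$, so a difference of degree $0$ gives a point of $\Jac(C)(k)$. Case (3) follows from case (1), because cuspidal divisors of degree $0$ are torsion. This is the Manin--Drinfeld theorem \cite{Drinfeld} for modular curves and a theorem of Rohrlich \cite{Rohrlich} for Fermat curves.
\end{proof}

\begin{remark}
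Two modular relations on overlapping pairs involve only three coordinates, and so fall under \cite{Papas3}. Granting that result, the case of Conjecture \ref{conj} not reached here is that of a curve with two \emph{disjoint} obstructed pairs.
\end{remark}

\begin{example}\label{ex}
Let $e\ge n\ge4$, and let $C$ be the Fermat curve $X^e+Y^e=1$, of genus $(e-1)(e-2)/2$. Choose distinct $e$-th roots of unity $\zeta_1,\dots,\zeta_n$ and arbitrary algebraic numbers $c_1,\dots,c_n$, and put
\[
j_a=c_a+\frac{Y}{X-\zeta_a}\qquad(1\le a\le n).
\]
These functions generate the function field of $C$, and $P_a=(e-1)\cdot(\zeta_a,0)$. Functions satisfying a modular equation are integral over one another, and so have the same poles. Hence the image of $C$ in $Y(1)^n$ is Hodge generic. It is not asymmetric, and no two of its coordinates degenerate together. By Corollary \ref{cor:main}, it contains only finitely many points lying on special subvarieties of codimension at least $2$.
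\end{example}

\end{document}
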